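\documentclass[12pt]{article}
\usepackage[width=16cm, height=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ad}{\operatorname{Ad}}
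\newcommand{\QCA}{\mathrm{QCA}}
\newcommand{\Az}{\mathrm{Az}}
\newcommand{\al}{\mathrm{al}}
\newcommand{\eps}{\varepsilon}

\title{Approximate quantum cellular automata\\ are classified by Azumaya nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in every dimension, an automorphism of a spin system that preserves locality up to a small error is close to one that has stretched exponential tails and is strictly local in one direction.
It follows that almost local automorphisms on $\Z^d$ are classified, up to Hamiltonian evolution and ancillas, by the Grothendieck group of Azumaya nets with tails on $\Z^{d-1}$.
This extends the converse to the Lieb--Robinson bounds of Ranard, Walter and Witteveen from spin chains to all dimensions.
\end{abstract}

\section{Introduction}

The time evolution of a spin system under a local Hamiltonian satisfies a Lieb--Robinson bound: it spreads each observable over a bounded distance, up to a rapidly decaying tail.
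The converse problem is to decide which automorphisms with this property come from a Hamiltonian.
For spin chains, Ranard--Walter--Witteveen \cite{RWW1} solve it by rounding the automorphism to a strictly local one, a \emph{quantum cellular automaton} (QCA), whose GNVW index \cite{GNVW} is then the only obstruction.
They have recently extended the rounding to finite circles \cite{RWW2}.
To our knowledge, no rounding theorem and no complete index has been available above dimension one; see the discussion in \cite{RWW2,KLH}.
In this paper, we construct a complete index in every dimension.

\medskip

A spin system on $\Z^d$ is an infinite tensor product $A$ of matrix algebras $A_x$, one for each site.
We call an automorphism $\alpha$ an \emph{$\eps$-QCA} if $\alpha$ and $\alpha^{-1}$ send each $A_x$ into the algebra of the neighboring sites, up to an error $\eps$.
The error is not assumed to decay with distance, and the dimensions of the $A_x$ are arbitrary.
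We call $\alpha$ \emph{almost local} if the errors decay faster than any power of the distance, as they do for Hamiltonian evolutions.

\medskip

For strict QCA, the substitute for the GNVW index comes from the coarse homology theory of Ludewig \cite{Ludewig}, which builds on work of Ji--Yang \cite{JiYang} and is closely related to the boundary algebras of Freedman--Hastings \cite{FH} and Haah \cite{Haah}.
A QCA maps the algebra of a half-space onto the algebra of a smaller half-space, tensored with an algebra that lives along the boundary.
The latter is an \emph{Azumaya net}, that is, a tensor factor of a spin system on $\Z^{d-1}$.
Half-spaces are flasque, so no other information survives, and one obtains
\[
\QCA(\Z^d) \cong K_0(\Az(\Z^{d-1})).
\]
Our plan is to run this argument in the presence of errors.
For $d \geq 2$, it fails at the first step.
Each of the infinitely many sites along the boundary contributes an error, so the image of a half-space algebra need not be close in norm to any algebra of the required form.
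Regrouping sites does not help, and the theorem of Christensen \cite{Christensen} that is used in dimension one needs exactly such a global bound.
The following result removes this obstacle.

\begin{maintheorem}
\label{ThmA}
For each $d$ there are $\eps_0, C, \theta > 0$ with the following property.
Every $\eps$-QCA on $\Z^d$ with $\eps \leq \eps_0$ agrees on each site, up to $C\eps$, with an automorphism $\gamma$ that is strictly local in the first coordinate direction and such that the tails of $\gamma$ and $\gamma^{-1}$ at distance $L$ are at most $C\eps \exp(-(L/C)^\theta)$.
\end{maintheorem}

No ancillas are used, and the constants do not depend on the local dimensions.
For $d=1$, this is the rounding theorem of \cite{RWW1}.
The automorphism $\gamma$ has an exact boundary algebra, which leads to our main result.

\begin{maintheorem}
\label{ThmB}
For every $d \geq 1$, the boundary algebra defines an isomorphism
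\[
\ind : \QCA^{\al}(\Z^d) \longrightarrow K_0(\Az^{\al}(\Z^{d-1}))
\]
from the group of almost local automorphisms, modulo Hamiltonian evolutions and ancillas, to the Grothendieck group of almost local Azumaya nets.
In particular, $\alpha \otimes \id$ is a Hamiltonian evolution for some system of ancillas if and only if $\ind(\alpha) = 0$.
\end{maintheorem}

Here a site may receive any finite number of ancillas.
Following Kubota \cite{Kubota}, we arrange them along auxiliary lattice directions; see \S\ref{SectionStable}.
In the plane, we can also round in the second direction, with a threshold that depends on the local dimension.

\begin{maintheorem}
\label{ThmC}
There is a number $r$ with the following property.
For all $q$ and all $\rho > 0$, there is $\eps > 0$ such that every $\eps$-QCA on $\Z^2$ with $\dim A_x \leq q$ for all $x$ agrees on each site, up to $\rho$, with a strict QCA of range $r$.
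\end{maintheorem}

The analytic input for all three theorems is a version of Christensen's theorem in which the errors are measured site by site (Prop.~\ref{PropMain}).
We prove it by a Newton iteration that is interleaved with coarse-graining.
Correcting an approximate homomorphism by averaging over a compact group is a classical device \cite{Kazhdan,Christensen}, and Kitaev \cite{Kitaev} uses it for error reduction in approximate $C^*$-algebras.
What is new here is that the corrections are local and uniform over an infinite system.
The other ingredient is the Azumaya property of $\alpha$ itself, namely that $\alpha \otimes \alpha^{-1}$ is a circuit \cite{ANW}.
It provides an exact, strictly local starting point for the iteration.

\medskip

Two things are not done in this paper.
We do not compute the group in Thm.~\ref{ThmB} for $d \geq 2$; its strict analog is not known in general either, although it is now known to be nontrivial for $d=3$ \cite{Yang,KLH}.
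We also do not decide whether $\eps$ in Thm.~\ref{ThmC} can be chosen independently of $q$.

\tableofcontents

\section{Spin systems and approximate locality}

In this section, we fix notation and record the estimates that pass from single sites to finite regions without reference to the local dimensions.

\subsection{Preliminaries on spin systems}

We equip $\Z^D$ with the maximum metric and write $Y^{+r}$ for the set of points at distance at most $r$ from $Y$.
A cube of side $L$ has $L^D$ points.
Unless stated otherwise, the constants in $O(\cdot)$ depend only on $D$.
Homomorphisms are unital $*$-homomorphisms.

\begin{definition}[spin systems]
A \emph{spin system} on $\Z^D$ is a family of full matrix algebras $A_x$, $x \in \Z^D$, where $A_x = \C$ is allowed.
We write $A_Y$ for the $C^*$-tensor product over $Y \subseteq \Z^D$, and $A = A_{\Z^D}$.
A \emph{subsystem} $N \subseteq A$ is a tensor product of unital matrix subalgebras $N_x \subseteq A_x$.
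\end{definition}

A subsystem $N$ and its commutant $N'$ are again spin systems.
Examples are the algebras $A_Y$ and the two factors of a sitewise tensor product $A \otimes B$.
We write $A_{\leq n}$, $A_{>n}$ and $A_{(m,n]}$ for the subsystems given by the corresponding conditions on the first coordinate.

Let $E_N$ be the trace-preserving conditional expectation onto $N$, and put $E_Y = E_{A_Y}$.
The maps $E_N$ and $E_Y$ commute.
Moreover, $E_N(b)$ is a norm limit of averages of $ubu^*$ over unitaries $u \in N'$.
For a linear map $\varphi$ and an algebra $M$, we write
\[
\varphi(M) \subseteq_\eps N \qquad \text{if} \qquad \|\varphi(a) - E_N\varphi(a)\| \leq \eps \|a\| \quad \text{for all } a \in M.
\]
Up to a factor of $2$, the norm on the left is the distance from $\varphi(a)$ to $N$.

\begin{lemma}
\label{LemmaSubadditive}
Let $M_1, \dots, M_s \subseteq A$ be commuting unital matrix subalgebras and let $M$ be the algebra they generate.
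Let $\varphi, \psi : A \to B$ be homomorphisms and $N \subseteq B$ a subsystem.
\begin{enumerate}[(1)]
\item $\|(\varphi - \psi)|_M\| \leq 2 \sum_i \|(\varphi - \psi)|_{M_i}\|$.
\item If $\varphi(M_i) \subseteq_{\eps_i} N$ for all $i$, then $\varphi(M) \subseteq_\eps N$ with $\eps = 4\sum_i \eps_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $z$ be the average of $\psi(v)\varphi(v)^*$ over the product of the unitary groups of the $M_i$.
Then $\|z - 1\| \leq \sum_i \|(\varphi - \psi)|_{M_i}\|$.
By invariance of the Haar measure, $\psi(a) z = z \varphi(a)$ for product unitaries $a$, hence for all $a \in M$.
Now use $\psi(a) - \varphi(a) = \psi(a)(1-z) + (z-1)\varphi(a)$.

(2) For a unitary $u \in N'$, the maps $\varphi$ and $\Ad_u \varphi$ differ by at most $2\eps_i$ on $M_i$.
Apply (1) and average over $u$.
\end{proof}

\subsection{Approximate QCA}

\begin{definition}[approximate locality]
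Let $\varphi, \psi : A \to B$ be homomorphisms of spin systems on $\Z^D$.
We denote by $\eta_L(\varphi)$ the least $\eta$ such that $\varphi(A_Q) \subseteq_\eta B_{Q^{+L}}$ for all cubes $Q$ of side $L$, and we put
\[
\dist(\varphi, \psi) = \sup_x \|(\varphi - \psi)|_{A_x}\|.
\]
\begin{enumerate}[(1)]
\item An \emph{$\eps$-QCA} is an isomorphism $\alpha$ with $\eta_1(\alpha) \leq \eps$ and $\eta_1(\alpha^{-1}) \leq \eps$.
\item $\varphi$ is \emph{almost local} if $\eta_L(\varphi) = O(L^{-\infty})$.
For an \emph{almost local isomorphism}, we require this of the inverse as well.
\item $\varphi$ has \emph{range $r$} if $\varphi(A_x) \subseteq B_{x^{+r}}$ for all $x$.
It has \emph{range $r$ in the first direction} if each $\varphi(A_x)$ is supported on the sites $y$ with $|y_1 - x_1| \leq r$.
\end{enumerate}
\end{definition}

The notation $O(L^{-\infty})$ means decay faster than every power, with constants that may depend on $\varphi$.
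By Lemma~\ref{LemmaSubadditive}, almost locality may be checked on single sites, uniformly in the site.
An isomorphism and its inverse have the same range in either sense, as one sees by taking commutants.

Lemma~\ref{LemmaSubadditive} also gives
\begin{equation}
\label{EqCubes}
\varphi(A_Q) \subseteq_{O(\eta_L(\varphi))} B_{Q^{+L}} \qquad \text{if the side of $Q$ lies between $L$ and $5L$},
\end{equation}
and therefore, for $L \geq 2$,
\begin{equation}
\label{EqComposition}
\eta_L(\varphi\psi) = O\bigl(\eta_{\lfloor L/2 \rfloor}(\varphi) + \eta_{\lfloor L/2 \rfloor}(\psi)\bigr).
\end{equation}
In the same way, if $\dist(\varphi, \tilde\varphi)$, $\dist(\psi, \tilde\psi)$ and $\eta_L(\psi)$ are $O(\eps)$ for some $L = O(1)$, then $\dist(\varphi\psi, \tilde\varphi\tilde\psi) = O(\eps)$.
In particular, an isomorphism that is $O(\eps)$-close to an $\eps$-QCA $\alpha$ has an inverse that is $O(\eps)$-close to $\alpha^{-1}$.
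We use these facts without further comment.

To \emph{regroup at scale $L_0$} means to tile $\Z^D$ by cubes of side $L_0$ and to regard each cube as one site.
After regrouping, $\eta_L$ is bounded by the former $\eta_{L_0L}$.
So an almost local isomorphism becomes an $\eps$-QCA for any prescribed $\eps > 0$.

\subsection{Hamiltonian evolutions}

\begin{definition}
Let $h_x(t) \in A$ be self-adjoint, continuous in $t \in [0,1]$ and uniformly bounded, with $\|h_x(t) - E_{x^{+r}}h_x(t)\| = O(r^{-\infty})$ uniformly in $x$ and $t$.
The time one map $\delta$ of the flow generated by the derivations $i\sum_x [h_x(t), \,\cdot\,]$ is called a \emph{Hamiltonian evolution}.
\end{definition}

We need two standard consequences of the Lieb--Robinson bounds; see \cite[\S3]{NSY} and \cite[\S2]{Sopenko}.
\begin{enumerate}[(H1)]
\item Hamiltonian evolutions are almost local automorphisms and form a group.
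\item Let $\delta^+$ be generated by the terms $h_x$ with $x_1 > 0$.
Then $\|(\delta^+ - \id)|_{A_x}\| \to 0$ as $x_1 \to -\infty$ and $\|(\delta^+ - \delta)|_{A_x}\| \to 0$ as $x_1 \to +\infty$, uniformly in the other coordinates.
\end{enumerate}
The group in (H1) is normal among almost local automorphisms, because $\alpha\delta\alpha^{-1}$ is generated by the terms $\alpha(h_x)$.

A \emph{circuit} is a finite composition of layers, each of which conjugates by unitary gates with disjoint supports of uniformly bounded diameter.
Circuits are Hamiltonian evolutions.
If $s$ is the sitewise swap on $A \otimes A$, then
\begin{equation}
\label{EqSwap}
\alpha \otimes \alpha^{-1} = (\alpha \otimes \id)\, s\, (\alpha \otimes \id)^{-1} s.
\end{equation}
Hence $\alpha \otimes \alpha^{-1}$ is a Hamiltonian evolution for every almost local automorphism $\alpha$.

\section{Rounding}

In this section, we prove Thm.~\ref{ThmA}.
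We first show that a circuit close to the identity can square a small error, and then we iterate this over growing scales.

\subsection{Squaring the error}

\begin{lemma}
\label{LemmaStep}
Let $\varphi : A \to B$ be a homomorphism, let $\psi : A \to B$ be a unital $*$-preserving linear contraction, and let $\eps \leq 1$.
Assume the following.
\begin{enumerate}[(a)]
\item $\varphi(A_x) \subseteq_\eta B_{x^{+1}}$ and $\psi(A_x) \subseteq_\eta B_{x^{+1}}$ for all $x$.
\item Whenever $a, b$ are supported in a common cube of side $13$, we have
\[
\|\psi(a) - \varphi(a)\| \leq \eps\|a\|, \qquad \|\psi(ab) - \psi(a)\psi(b)\| \leq \eps^2\|a\|\|b\|.
\]
\end{enumerate}
Then there is a circuit $\upsilon$ with $7^D$ layers and gates $e^{K_x}$, where $K_x \in B_{x^{+3}}$ is skew-adjoint and $\|K_x\| \leq \eps$, such that $\|(\upsilon\varphi - \psi)|_{A_x}\| = O(\eps^2 + \eta)$ for all $x$.
\end{lemma}

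\begin{proof}
We write $\approx$ for equality up to $O(\eps^2 + \eta)$.
For a local unitary $v$, put $c(v) = (\psi(v) - \varphi(v))\varphi(v)^*$.
For a finite set $S$, let $G_S$ be the product of the unitary groups of the $A_x$, $x \in S$, and put
\[
k_S = \int_{G_S} c(v)\, dv, \qquad T_S(b) = \int_{G_S} \varphi(v)\, b\, \varphi(v)^*\, dv.
\]
The maps $T_S$ are commuting contractions, and $T_S$ is the product of the $T_z$, $z \in S$.

Fix a site $x_0$ and let $\Lambda = x_0^{+6}$.
For $u, v \in G_\Lambda$, assumption (b) gives $\|c(v)\| \leq \eps$ and
\[
c(uv) \approx c(u) + \varphi(u)\, c(v)\, \varphi(u)^*.
\]
We draw three conclusions.
Taking $v = u^*$ gives $c(u) + c(u)^* \approx 0$, so $k_x + k_x^* \approx 0$.
Integrating over $v \in G_\Lambda$ gives
\begin{equation}
\label{EqInner}
\psi(u) - \varphi(u) \approx [k_\Lambda, \varphi(u)].
\end{equation}
Integrating over $u \in G_S$ and $v \in G_x$, with $x \notin S$, gives $k_{S \cup \{x\}} \approx k_S + T_S(k_x)$.
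With respect to the lexicographic order on $\Z^D$, we therefore have
\begin{equation}
\label{EqTelescope}
k_\Lambda \approx \sum_{x \in \Lambda} T_{\{z \in \Lambda \,\mid\, z < x\}}(k_x).
\end{equation}

By (a), $k_x$ lies within $O(\eta)$ of $B_{x^{+1}}$, so $T_z(k_x) \approx k_x$ if $|z - x| > 2$.
Hence in the term of \eqref{EqTelescope} indexed by $x$, we may discard all $z \notin x^{+2}$, and the term lies within $O(\eta)$ of $B_{x^{+3}}$.
Define $K_x$ to be the skew-adjoint part of
\[
E_{x^{+3}}\, T_{\{z \in x^{+2} \,\mid\, z < x\}}(k_x).
\]
It does not depend on $x_0$, and $\|K_x\| \leq \eps$.
If $|x - x_0| \leq 4$, then $x^{+2} \subseteq \Lambda$, and the term indexed by $x$ is $\approx K_x$.
If $|x - x_0| > 4$, then the commutator of this term with $\varphi(u)$ is $O(\eta)$ for $u \in G_{x_0}$.
So \eqref{EqInner} becomes
\begin{equation}
\label{EqFirstOrder}
\psi(u) \approx \varphi(u) + \sum_{|x - x_0| \leq 4} [K_x, \varphi(u)], \qquad u \in G_{x_0}.
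\end{equation}

Sort the gates $e^{K_x}$ into layers according to the residue of $x$ modulo $7$, and let $\upsilon$ be the resulting circuit.
Only $O(1)$ gates affect an element of $B_{x_0^{+1}}$.
Expanding them to first order shows that $\upsilon\varphi(u)$ agrees with the right hand side of \eqref{EqFirstOrder} up to $O(\eps^2 + \eta)$.
This proves the lemma, since the unit ball of $A_{x_0}$ is the convex hull of its unitaries.
\end{proof}

\subsection{Tame homomorphisms}

The circuit of Lemma~\ref{LemmaStep} has range at most $R := 6 \cdot 7^D$.
We put $M := 4(R+1)$ and $\theta := \log 2 / \log M$.

\begin{definition}[tameness]
A \emph{profile} is a non-increasing function $w : [1, \infty) \to (0,1]$ with $w(L) = O(L^{-\infty})$ and
\[
w(L)^2 \leq w(ML) \leq \tfrac12 w(L).
\]
Given a profile $w$ and $\eps > 0$, a homomorphism $\varphi$ is \emph{tame} with constant $C$ if
\[
\eta_L(\varphi) \leq C\eps\, w(L/C) \qquad \text{for all } L \geq C.
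\]
An automorphism $\delta$ is \emph{small} if it is a Hamiltonian evolution, $\delta$ and $\delta^{-1}$ are tame, and $\dist(\delta^{\pm 1}, \id) = O(\eps)$.
\end{definition}

The basic example of a profile is $w(L) = \exp(-L^\theta)$.
A homomorphism of range $O(1)$ is tame for every profile.
Restrictions of tame homomorphisms to subsystems are tame, and so are compositions, by \eqref{EqComposition}.

From now on, we suppress the constants.
In every statement about tame homomorphisms, $\eps$ is assumed to be sufficiently small.
The bound on $\eps$ and the constants in the conclusion depend only on $D$, $w$ and the constants in the hypotheses.

\begin{proposition}
\label{PropMain}
Let $\varphi : A \to B$ be tame.
\begin{enumerate}[(1)]
\item If $\psi : A \to B$ is tame and $\dist(\varphi, \psi) = O(\eps)$, then $\psi = \delta\varphi$ for a small automorphism $\delta$ of $B$.
\item If $N \subseteq B$ is a subsystem with $\varphi(A_x) \subseteq_{O(\eps)} N$ for all $x$, then $\delta\varphi(A) \subseteq N$ for a small automorphism $\delta$ of $B$.
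\end{enumerate}
\end{proposition}

\begin{proof}
Let $C$ be a tameness constant for the given maps.
Fix an even integer $L_0 \geq 2C$ and put $L_k = L_0M^k$ and $w_k = w(L_k/2C)$.
Choose nested tilings of $\Z^D$ by cubes of side $L_k$, which we call \emph{$k$-blocks}.

We construct circuits $\upsilon_k$ by applying Lemma~\ref{LemmaStep} with the $k$-blocks as sites.
Thus $\upsilon_k$ has range at most $(R+1)L_k$, and $\delta_k := \upsilon_{k-1} \cdots \upsilon_0$ has range at most $2(R+1)L_{k-1} = L_k/2$.
Start with $\delta_0 = \id$.
Given $\delta_k$, put $\varphi_k = \delta_k\varphi$, and put $\psi_k = \psi$ in case (1) and $\psi_k = E_N\varphi_k$ in case (2).
Let
\[
\eps_k = \sup \bigl\{ \|(\psi_k - \varphi_k)|_{A_Q}\| \;\big|\; Q \text{ a $k$-block} \bigr\}.
\]
At $k=0$, this is $O(\eps)$ by Lemma~\ref{LemmaSubadditive}.

By \eqref{EqCubes} and the bound on the range of $\delta_k$, assumption (a) of Lemma~\ref{LemmaStep} holds for $\varphi_k$ and $\psi_k$ with $\eta = O(\eps w_k)$.
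Assumption (b) holds with $O(\eps_k)$ in place of $\eps$.
This follows from Lemma~\ref{LemmaSubadditive} and, in case (2), from the identity
\[
E_N(ab) - E_N(a)E_N(b) = E_N\bigl((a - E_Na)(b - E_Nb)\bigr).
\]
We obtain $\upsilon_k$ such that $\varphi_{k+1}$ is $O(\eps_k^2 + \eps w_k)$-close to $\psi_k$ on each $k$-block.
In case (2), $\psi_k$ takes values in $N$.
A $(k+1)$-block consists of $M^D$ many $k$-blocks, so in both cases Lemma~\ref{LemmaSubadditive} gives
\[
\eps_{k+1} \leq C_1(\eps_k^2 + \eps w_k).
\]
Since $w_{k-1}^2 \leq w_k$, induction shows that
\begin{equation}
\label{EqDecay}
\eps_k \leq C_2\, \eps\, w_{k-1} \qquad (k \geq 1),
\end{equation}
provided that $C_2 \geq 2C_1$ is large enough for the case $k=1$ and that $C_1C_2\eps \leq \frac12$.
In particular, the errors stay small and the construction can be continued.

Let $b \in B$ be a contraction supported in a cube $Q$ of side $L < L_{k+1}$.
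For $j \geq k$, both $b$ and $\delta_j(b)$ are supported on $O(1)$ many $j$-blocks.
Hence $\|\delta_{j+1}^{\pm 1}(b) - \delta_j^{\pm 1}(b)\| = O(\eps_j)$.
So $\delta_j$ and $\delta_j^{-1}$ converge pointwise to an automorphism $\delta$ and its inverse, with
\[
\|\delta^{\pm 1}(b) - \delta_k^{\pm 1}(b)\| = O\Bigl(\sum_{j \geq k} \eps_j\Bigr).
\]
For $k=0$, this gives $\dist(\delta^{\pm 1}, \id) = O(\eps)$.
If $k \geq 1$ and $L_k \leq L$, then $\delta_k^{\pm 1}(b) \in B_{Q^{+L}}$, and the sum is $O(\eps w_{k-1})$ by \eqref{EqDecay}.
So $\delta^{\pm 1}$ are tame.
Since $\eps_k \to 0$, the limit $\delta\varphi$ equals $\psi$ in case (1) and takes values in $N$ in case (2).

Finally, run the layers of $\upsilon_k$ one after another in the time interval $[1 - 2^{-k}, 1 - 2^{-k-1}]$, switching each on and off continuously.
The Hamiltonian terms in this interval have norm $O(2^k\eps_k)$ and diameter $O(L_k)$.
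By \eqref{EqDecay}, $2^k\eps_kL_k^p \to 0$ for every $p$.
Hence $\delta$ is a Hamiltonian evolution.
\end{proof}

\subsection{The rounding theorem}

The following is the precise form of Thm.~\ref{ThmA}.

\begin{theorem}
\label{ThmRounding}
There are constants $\eps_0, C > 0$, depending only on $D$, with the following property.
For every $\eps$-QCA $\alpha : A \to B$ with $\eps \leq \eps_0$, there is an isomorphism $\gamma : A \to B$ of range $2$ in the first direction such that
\[
\dist(\gamma, \alpha) \leq C\eps, \qquad \eta_L(\gamma^{\pm 1}) \leq C\eps \exp\bigl(-(L/C)^\theta\bigr) \quad \text{for all } L \geq 1.
\]
\end{theorem}

\begin{proof}
We use the profile $w(L) = \exp(-L^\theta)$, and ``close'' means at distance $O(\eps)$.

\emph{Step 1: There is an isomorphism $\beta$ close to $\alpha$ such that $\beta^{\pm 1}$ are tame.}
Let $s_x \in A_x \otimes A_x$ be the swap unitary and put $S_x = (\alpha \otimes \id)(s_x) \in B \otimes A$.
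These unitaries commute.
For $a \in A_x$, the product of the $S_y$ over any finite set containing $x$ conjugates $1 \otimes a$ to $\alpha(a) \otimes 1$.
By Lemma~\ref{LemmaSubadditive}(2) and polar decomposition, $S_x$ is within $8\eps$ of a unitary $S_x'$ supported on $x^{+1}$.
Sort the gates $S_x'$ into layers according to the residue of $x$ modulo $3$, and call the resulting circuit $\Theta$.
Then $\varphi(a) := \Theta(1 \otimes a)$ is a homomorphism of range $O(1)$.
Only $O(1)$ gates affect $1 \otimes A_x$.
Replacing them by the $S_y$ shows that $\varphi$ is close to $a \mapsto \alpha(a) \otimes 1$.

Now Prop.~\ref{PropMain}(2), with $N = B \otimes 1$, gives a tame homomorphism $\beta : A \to B$ close to $\alpha$.
In the same way, we get a tame homomorphism $\beta' : B \to A$ close to $\alpha^{-1}$.
By Prop.~\ref{PropMain}(1), $\beta\beta'$ is a small automorphism.
So $\beta$ is surjective.
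It is injective because $A$ is simple, and $\beta^{-1} = \beta'(\beta\beta')^{-1}$ is tame.

\emph{Step 2: For each $n$, there is an isomorphism $\beta_n$ close to $\alpha$ such that $\beta_n^{\pm 1}$ are tame and}
\begin{equation}
\label{EqSandwich}
B_{\leq n-1} \subseteq F_n := \beta_n(A_{\leq n}) \subseteq B_{\leq n+1}.
\end{equation}
Apply Prop.~\ref{PropMain}(2) to $\beta|_{A_{\leq n}}$ and $N = B_{\leq n+1}$.
We get a small $\delta_1$ such that $\tilde\beta := \delta_1\beta$ maps $A_{\leq n}$ into $B_{\leq n+1}$.
Applying it again to $\tilde\beta^{-1}|_{B_{\leq n-1}}$ and $N = A_{\leq n}$, we get a small $\delta_2$ with
\[
\tilde\beta\delta_2\tilde\beta^{-1}(B_{\leq n-1}) \subseteq \tilde\beta(A_{\leq n}) \subseteq B_{\leq n+1}.
\]
This homomorphism $B_{\leq n-1} \to B_{\leq n+1}$ is tame and close to the inclusion.
By Prop.~\ref{PropMain}(1), it is the restriction of a small automorphism $\delta_3$ of the spin system $B_{\leq n+1}$.
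Extend $\delta_3$ by the identity and put $\beta_n = \delta_3^{-1}\tilde\beta$.
All constants are independent of $n$.

\emph{Step 3: Gluing.}
Let $n$ be even.
By \eqref{EqSandwich}, we have $F_{n-2} \subseteq F_n$, so $\beta_n^{-1}\beta_{n-2}$ maps $A_{\leq n-2}$ into $A_{\leq n}$.
It is tame and close to the inclusion, hence it is the restriction of a small automorphism $\delta$ of $A_{\leq n}$.
Then $\beta_n\delta$ maps $A_{\leq n}$ onto $F_n$ and $A_{\leq n-2}$ onto $F_{n-2}$.
It therefore restricts to an isomorphism
\begin{equation}
\label{EqSlab}
\gamma_n : A_{(n-2,n]} \longrightarrow F_{n-2}' \cap F_n \subseteq B_{(n-3,n+1]}.
\end{equation}
The images of the $\gamma_n$ commute with each other.
So together they define a homomorphism $\gamma : A \to B$, which is close to $\alpha$ and has range $2$ in the first direction.

A cube of side $L$ meets at most $L$ of the slabs.
By Lemma~\ref{LemmaSubadditive}, the bound for $\eta_L(\gamma)$ is thus worse than that for the $\gamma_n$ by a factor $O(L)$.
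For our profile, this factor is absorbed by enlarging the constant, so $\gamma$ is tame.
By Prop.~\ref{PropMain}(1), $\gamma$ differs from $\beta$ by a small automorphism.
Hence it is an isomorphism with tame inverse.
For $L = O(1)$, the stated bound on $\eta_L$ follows from the closeness of $\gamma^{\pm 1}$ to $\alpha^{\pm 1}$.
\end{proof}

To apply these results to almost local automorphisms, we have to make them tame.

\begin{lemma}
\label{LemmaProfile}
For every uniformly almost local family of homomorphisms, there is a profile $w(L) \geq \exp(-L^\theta)$ with the following property.
For every $\eps > 0$, after regrouping at any sufficiently large scale, all members satisfy $\eta_L \leq \eps\, w(L)$ for all $L \geq 1$.
\end{lemma}

\begin{proof}
Let $f = O(L^{-\infty})$ be a non-increasing common bound for the $\eta_L$.
Put $g_k = \kappa \sup_{j \geq k} 2^{j-k}f(M^j)^{1/2}$, with $\kappa > 0$ so small that $g_0 \leq 1/e$.
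Define $w_0 = 1/e$ and $w_{k+1} = \max(g_{k+1}, w_k^2)$.
Then $w_k \geq g_k$ and $w_k^2 \leq w_{k+1} \leq w_k/2$, and for $k \geq 1$,
\[
\exp(-2^k) \leq w_k \leq \max\bigl(g_{\lfloor k/2 \rfloor}, \exp(-2^{k/2})\bigr).
\]
So $w(L) := w_k$ for $M^k \leq L < M^{k+1}$ defines a profile with $w(L) \geq \exp(-L^\theta)$.
Finally, $f(L_0L) \leq f(L_0)^{1/2}f(L)^{1/2} \leq \kappa^{-1}f(L_0)^{1/2}w(L)$.
\end{proof}

\begin{corollary}
\label{CorollaryHamiltonian}
The following statements hold without ancillas.
\begin{enumerate}[(1)]
\item Every almost local automorphism is of the form $\delta\gamma$, where $\delta$ is a Hamiltonian evolution and $\gamma$ has finite range in the first direction and stretched exponential tails.
\item Let $(\alpha_t)_{t \in [0,1]}$ be a path of automorphisms that is continuous for $\dist$, with $\alpha_t^{\pm 1}$ uniformly almost local.
Then $\alpha_1\alpha_0^{-1}$ is a Hamiltonian evolution.
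\end{enumerate}
\end{corollary}

\begin{proof}
Regroup as in Lemma~\ref{LemmaProfile}.
For (1), take $\gamma$ from Thm.~\ref{ThmRounding} and apply Prop.~\ref{PropMain}(1).
For (2), subdivide the path and apply Prop.~\ref{PropMain}(1) to each pair of consecutive points.
\end{proof}

\section{The index}

In this section, we attach an Azumaya net to an almost local automorphism and prove Thm.~\ref{ThmB}.
We then use the same boundary algebras to prove Thm.~\ref{ThmC}.

\subsection{Ancillas and Azumaya nets}
\label{SectionStable}

The Eilenberg swindle requires an unbounded number of ancillas per site.
In the strict theory,one may simply allow the local dimensions to be unbounded.
With tails, the errors of all ancillas at one site would add up, so we keep them apart, as in \cite{Kubota}.

\begin{definition}[stable equivalence]
A \emph{spin system over $\Z^d$} is a spin system on $\Z^d \times \Z^l$, for some $l \geq 0$, with only finitely many nontrivial sites above each point of $\Z^d$.
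We identify $\Z^l$ with $\Z^l \times \{0\} \subseteq \Z^{l+1}$, and locality always refers to the metric of $\Z^{d+l}$.

Two almost local automorphisms $\alpha, \beta$ of spin systems over $\Z^d$ are \emph{stably equivalent} if $\alpha \otimes \beta^{-1} \otimes \id_C$ is a Hamiltonian evolution for some spin system $C$ over $\Z^d$.
We write $\QCA^{\al}(\Z^d)$ for the set of equivalence classes.
\end{definition}

It follows from \eqref{EqSwap} and (H1) that this is an equivalence relation and that $\QCA^{\al}(\Z^d)$ is an abelian group under the tensor product.
For automorphisms of the same system, we have $[\alpha\beta] = [\alpha] + [\beta]$.
The class $[\alpha]$ vanishes if and only if $\alpha \otimes \id_C$ is a Hamiltonian evolution for some $C$.

The next statement is the analog of vanishing on flasque spaces.

\begin{proposition}
\label{PropFlasque}
If $\alpha$ is the identity on $A_{\leq m}$ or on $A_{>m}$, then $[\alpha] = 0$.
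\end{proposition}

\begin{proof}
By symmetry, we consider the first case.
Then $\alpha$ preserves the commutant $A_{>m}$, and we may assume that $A = A_{>m}$.
Introduce a new auxiliary coordinate $j$.
At each height $j \geq 0$, place a copy of $A$ translated by $j$ in the first direction.
Only finitely many nontrivial sites lie above each point of $\Z^d$, and corresponding sites of consecutive copies are neighbors.

Pair the copies as $(0,1), (2,3), \dots$ and apply \eqref{EqSwap} to all pairs at once.
This shows that $\alpha \otimes \alpha^{-1} \otimes \alpha \otimes \alpha^{-1} \otimes \cdots$ is a Hamiltonian evolution.
The pairing $(1,2), (3,4), \dots$ shows the same for $\id \otimes \alpha \otimes \alpha^{-1} \otimes \alpha \otimes \cdots$.
The product of the two is $\alpha \otimes \id$.
\end{proof}

The Azumaya nets of \cite{Ludewig} are functors on bounded sets.
In the presence of tails, a tensor factor need not contain any strictly local element apart from the scalars.
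We therefore express locality through automorphisms of the ambient spin system.

\begin{definition}[Azumaya nets]
\label{DefAzumaya}
Let $B$ be a spin system over $\Z^d$.
A \emph{factorization} of $B$ is a pair of commuting unital $C^*$-subalgebras $\sA, \sA'$ such that multiplication is an isomorphism $\sA \otimes \sA' \cong B$.
Given factorizations of $B_1$ and $B_2$ and a $*$-isomorphism $\varphi : \sA_1 \to \sA_2$, the \emph{exchange} of $\varphi$ is the involution
\[
\sigma_\varphi(a_1a_1' \otimes a_2a_2') = \varphi^{-1}(a_2)\,a_1' \otimes \varphi(a_1)\,a_2'
\]
of $B_1 \otimes B_2$.
We call $\sA$, together with its factorization, an \emph{almost local Azumaya net} if the exchange $\sigma_{\sA}$ of $\id_{\sA}$ is almost local.
We call $\varphi$ an \emph{isomorphism of nets} if $\sigma_\varphi$ is almost local.
\end{definition}

On $B_1 \otimes B_2 \otimes B_3$, we have $\sigma_{\psi\varphi} = \sigma_\varphi\sigma_\psi\sigma_\varphi$.
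Moreover, $\sigma_{\varphi \otimes \psi} = \sigma_\varphi \otimes \sigma_\psi$.
So almost local Azumaya nets form a symmetric monoidal groupoid $\Az^{\al}(\Z^d)$.
Its \emph{Grothendieck group} $K_0(\Az^{\al}(\Z^d))$ is the group completion of the monoid of isomorphism classes.

\begin{lemma}
\label{LemmaFormal}
Let $\sA \subseteq B$ be an almost local Azumaya net.
\begin{enumerate}[(1)]
\item So is $\sA'$, and multiplication $\sA \otimes \sA' \to B$ is an isomorphism of nets.
\item If $\Theta : B \to \tilde B$ is an almost local isomorphism, then $\Theta(\sA)$ is an almost local Azumaya net and $\Theta|_{\sA}$ is an isomorphism of nets.
\item Every subsystem is an almost local Azumaya net.
An isomorphism of nets between spin systems is the same as an almost local isomorphism.
\item If $N$ is a spin system, then $\id_N \otimes \varphi$ is an isomorphism of nets if and only if $\varphi$ is.
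\end{enumerate}
\end{lemma}

\begin{proof}
For (1), $\sigma_{\sA'}$ is the composition of $\sigma_{\sA}$ with the sitewise swap, and the exchange of the multiplication map is a product of a copy of $\sigma_{\sA}$ and a copy of $\sigma_{\sA'}$.
For (2), conjugate $\sigma_{\sA}$ by $\Theta \otimes \Theta$ and by $\id \otimes \Theta$.
For (3), the exchange of a subsystem acts sitewise, and the exchange of an isomorphism $\varphi$ of spin systems is $\varphi \otimes \varphi^{-1}$ followed by a swap.
For (4), the exchange of $\id_N \otimes \varphi$ is the tensor product of $\sigma_\varphi$ with the swap of $N$.
\end{proof}

\subsection{The boundary net}

Let $\gamma$ be an almost local automorphism of a spin system $A$ over $\Z^d$, of range $r \geq 1$ in the first direction.
For $m \leq n - r$, we have
\[
A_{\leq m} \subseteq \gamma(A_{\leq n}) \subseteq A_{\leq n+r}.
\]
A unital $C^*$-subalgebra $F \subseteq A$ that contains a subsystem $N$ equals $N \otimes (F \cap N')$.
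Indeed, one expands $f \in F$ in the matrix units of $N_\Lambda$, applies $E_{N'}$ to the coefficients, and lets the finite set $\Lambda$ grow.
Both operations preserve $F$.
Hence
\[
\gamma(A_{\leq n}) = A_{\leq m} \otimes \sA, \qquad \gamma(A_{>n}) = \sA' \otimes A_{>n+r}
\]
for a factorization $\sA, \sA'$ of the slab $A_{(m,n+r]}$.

We regard slabs as spin systems over $\Z^{d-1}$ by merging the sites that differ only in the first coordinate.
By Lemma~\ref{LemmaFormal}, the exchange of $\gamma(A_{\leq n})$ is almost local.
Its restriction to the slab is $\sigma_{\sA}$.
So $\sA$ is an almost local Azumaya net over $\Z^{d-1}$, which we call the \emph{boundary net} of $\gamma$.

\begin{definition}[index]
We put $\ind(\gamma) := [\sA] - [A_{(m,n]}] \in K_0(\Az^{\al}(\Z^{d-1}))$.
\end{definition}

Enlarging $r$ does not change the isomorphism class of $\sA$.
Decreasing $m$ tensors both terms with the same spin system.
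Increasing $n$ by one tensors the second term with $A_{(n,n+1]}$ and the first with $\gamma(A_{(n,n+1]})$, and these are isomorphic by Lemma~\ref{LemmaFormal}.
So the index is independent of $r$, $m$ and $n$.
It is additive under tensor products, and $\ind(\id) = 0$.

\begin{lemma}
\label{LemmaHalfSpace}
Let $\gamma_1, \gamma_2$ be automorphisms of $A$ of range $2$ in the first direction, with $\gamma_i^{\pm 1}$ tame.
Suppose that $\|(\gamma_1 - \gamma_2)|_{A_x}\| = O(\eps)$ for all $x$ in a half-space $\{x_1 \leq n\}$, or for all $x$ in a half-space $\{x_1 > n\}$.
Then $\ind(\gamma_1) = \ind(\gamma_2)$.
\end{lemma}

\begin{proof}
In the first case, $\gamma_1^{-1}$ and $\gamma_2^{-1}$ restrict to tame homomorphisms $A_{\leq n-2} \to A_{\leq n}$ at distance $O(\eps)$.
By Prop.~\ref{PropMain}(1), there is a small automorphism $\delta$ of $A_{\leq n}$ with $\delta\gamma_1^{-1} = \gamma_2^{-1}$ on $A_{\leq n-2}$.
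Then $\gamma_2\delta\gamma_1^{-1}$ maps $\gamma_1(A_{\leq n})$ onto $\gamma_2(A_{\leq n})$ and is the identity on $A_{\leq n-2}$.
By Lemma~\ref{LemmaFormal}(2) and (4), it induces an isomorphism $\sA_1 \cong \sA_2$ of the boundary nets.

In the second case, the same argument gives $\sA_1' \cong \sA_2'$.
This suffices, because $[\sA_i] + [\sA_i'] = [A_{(n-2,n+2]}]$.
\end{proof}

\begin{proposition}
\label{PropInvariance}
If $\gamma$ is a Hamiltonian evolution of finite range in the first direction, then $\ind(\gamma) = 0$.
\end{proposition}

\begin{proof}
Let $\gamma^+$ be the truncated evolution from (H2).
Regroup as in Lemma~\ref{LemmaProfile}, so that $\gamma$, $\gamma^+$ and their inverses are tame with $\eps$ small and $\gamma$ has range $1$ in the first direction.
This does not change which maps are almost local, so it does not affect the index.
Let $\tilde\gamma$ be the rounding of $\gamma^+$ from Thm.~\ref{ThmRounding}.
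By (H2), $\tilde\gamma$ is $O(\eps)$-close to $\id$ on some left half-space and to $\gamma$ on some right half-space.
Lemma~\ref{LemmaHalfSpace} gives $\ind(\gamma) = \ind(\tilde\gamma) = \ind(\id) = 0$.
\end{proof}

By Corollary~\ref{CorollaryHamiltonian}(1), every class in $\QCA^{\al}(\Z^d)$ has a representative of finite range in the first direction.
If $\gamma_1$ and $\gamma_2$ are two of these, then Prop.~\ref{PropInvariance} applies to $\gamma_1 \otimes \gamma_2^{-1} \otimes \id_C$ and to $\gamma_2 \otimes \gamma_2^{-1}$.
Hence $\ind(\gamma_1) = \ind(\gamma_2)$, and the index is a well-defined group homomorphism on $\QCA^{\al}(\Z^d)$.

\subsection{The classification}

We can now prove Thm.~\ref{ThmB}.
At this point, the argument is parallel to that for strict QCA in \cite{Haah,Ludewig}.

\begin{theorem}
\label{ThmIndex}
The homomorphism $\ind : \QCA^{\al}(\Z^d) \to K_0(\Az^{\al}(\Z^{d-1}))$ is bijective.
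\end{theorem}

\begin{proof}
For surjectivity, let $\sA \subseteq B$ be an almost local Azumaya net over $\Z^{d-1}$.
Place a copy of $B$ in each hyperplane $\{x_1 = n\}$.
Let $\gamma$ move each copy of $\sA$ to the next hyperplane on the right and fix each copy of $\sA'$.
On a single copy of $B$, both $\gamma$ and $\gamma^{-1}$ are given by $b \mapsto \sigma_{\sA}(b \otimes 1)$, where the second factor is a neighboring copy.
So $\gamma$ is almost local.
Its boundary net for $m = -1$ and $n = 0$ is $B \otimes \sA$, hence $\ind(\gamma) = [\sA]$.
These classes generate the Grothendieck group.

For injectivity, let $\gamma$ have finite range in the first direction and index zero.
Then $\sA \otimes \sC \cong A_{(m,n]} \otimes \sC$ for some almost local Azumaya net $\sC$.
After tensoring with $\sC'$, we may assume that $\sC$ is a spin system.
Place it in the hyperplane $\{x_1 = n\}$ and replace $\gamma$ by $\gamma \otimes \id_{\sC}$.
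This tensors both $\sA$ and $A_{(m,n]}$ with $\sC$.
We may thus assume that there is an isomorphism of nets $\varphi : \sA \to A_{(m,n]}$.
By Lemma~\ref{LemmaFormal}, the composition
\[
\gamma_- : A_{\leq n} \xrightarrow{~~\gamma~~} A_{\leq m} \otimes \sA \xrightarrow{~\id \otimes \varphi~} A_{\leq n}
\]
is an almost local automorphism.
Extend it by the identity on $A_{>n}$.
Then $\gamma_+ := \gamma_-\gamma^{-1}$ is the identity on $A_{\leq m}$.
By Prop.~\ref{PropFlasque}, we get $[\gamma] = [\gamma_-] - [\gamma_+] = 0$.
\end{proof}

\begin{example}
For $d=1$, an Azumaya net over a point is a matrix algebra.
The Grothendieck group is $\Q_{>0}$, and we recover the index of \cite{GNVW,RWW1}.
\end{example}

\begin{remark}
The index extends to automorphisms whose errors do not decay at all.
For $\eps$ small, any two roundings of an $\eps$-QCA as in Thm.~\ref{ThmRounding} differ by a Hamiltonian evolution, by Prop.~\ref{PropMain}(1).
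The same holds for the roundings of two $\eps$-QCA at distance $O(\eps)$.
Thus $\eps$-QCA have a well-defined, locally constant index.
Similarly, if $\eta_L(\alpha^{\pm 1}) \to 0$ at any rate, then the roundings of $\alpha$ at the scales $2^k$ and $2^{k+1}$ differ by a Hamiltonian evolution for large $k$.
In this sense, slowly decaying tails produce no new classes.
\end{remark}

\begin{remark}
It matters that the number of ancillas per site is not bounded.
For instance, for $d \geq 2$ a translation in the first direction is a product of two automorphisms supported on half-spaces in the second direction, so it is stably trivial by the argument of Prop.~\ref{PropFlasque}.
The same happens for strict QCA with unbounded local dimensions.
\end{remark}

\subsection{Rounding in the plane}

We finally prove Thm.~\ref{ThmC}.
We use the following theorem of Freedman--Hastings \cite[\S3]{FH}; see \cite{Haah} for the setting of infinite lattices.
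Let $\sA, \sA'$ be the factorization of a strip $A_{(n-1,n+1]}$ given by a strict QCA of range one on $\Z^2$.
Then each of $\sA$ and $\sA'$ is generated by pairwise commuting matrix algebras, each of which is supported on at most $c$ consecutive positions of the strip.
Here $c$ is an absolute constant.

\begin{proof}[Proof of Thm.~\ref{ThmC}]
Fix $q$.
We write $o(1)$ for quantities that tend to zero with $\eps$, uniformly over all $\eps$-QCA $\alpha$ with $\dim A_x \leq q$.
Consider any sequence of these with $\eps \to 0$, each translated by an arbitrary vector.
Along a subsequence, the dimension at each site stabilizes, and $\alpha^{\pm 1}$ converge on local elements to a strict QCA of range one and its inverse.
We refer to this as \emph{compactness}.

Let $n$ be even.
We regard the strip $B = A_{(n-1,n+1]}$ as a spin chain, and subscripts on $B$ refer to the second coordinate.
Let $\Sigma$ be the exchange of $\alpha(A_{\leq n})$ on $A \otimes A$.

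Suppose first that $\alpha$ is strict, so that $\Sigma$ restricts to $\sigma_{\sA}$ on $B \otimes B$.
Given $p$, let $P$ be generated by those of the matrix algebras above, in both $\sA$ and $\sA'$, whose intervals of support meet $(-\infty, p]$.
Then $B_{\leq p} \subseteq P \subseteq B_{\leq p+c}$.
Hence
\begin{equation}
\label{EqCut}
P = B_{\leq p} \otimes K_p, \qquad P' = K_p' \otimes B_{>p+c}
\end{equation}
for a matrix subalgebra $K_p \subseteq B_{(p,p+c]}$ with commutant $K_p'$.
The exchange $\Sigma$ preserves both $P \otimes P$ and $P' \otimes P'$.

Now let $\alpha$ be general.
By compactness, for each $p \in c\Z$ we can choose $K_p$ such that, with $P, P'$ defined by \eqref{EqCut}, these two invariance statements hold up to $o(1)$ for contractions supported within distance $2c$ of $p$.
The algebras $Z_p := K_p' \otimes K_{p+c}$ form a new decomposition of $B$ into sites, and $\Sigma$ preserves $Z_p \otimes Z_p$ up to $o(1)$.

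We claim that on $Z_p \otimes Z_p$, the map $\Sigma$ is $o(1)$-close to the exchange of some matrix subalgebra $N_p \subseteq Z_p$.
The matrix subalgebras of a fixed matrix algebra form a compact set in which nearby points are conjugate by a unitary close to $1$.
So by compactness, it suffices to consider a strict $\sigma_{\sA}$ that preserves $Z \otimes Z$ exactly, for a matrix subalgebra $Z \subseteq B$.
Taking partial traces of $\sigma_{\sA}(z \otimes 1)$ shows that the conditional expectations onto $\sA$ and $\sA'$ preserve $Z$.
Since $\sigma_{\sA}(z \otimes 1)$ lies in $\sA' \otimes \sA$, it then lies in $(\sA' \cap Z) \otimes (\sA \cap Z)$.
Multiplying the two tensor factors gives back $z$.
So $Z = (\sA \cap Z) \otimes (\sA' \cap Z)$, which proves the claim.

Put
\[
F_n := A_{\leq n-1} \otimes \bigotimes_p N_p.
\]
This is a subsystem once the strip is decomposed into the sites $Z_p$, which changes positions by a bounded amount.
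On each site, $\Sigma$ is $o(1)$-close to the exchange of $F_n$.
Indeed, to the left of the strip both are close to the swap, and to the right both are close to the identity.
Taking partial traces, we find that $\alpha$ maps each site of $A_{\leq n}$ into $F_n$, and $\alpha^{-1}$ maps each site of $F_n$ into $A_{\leq n}$, up to $o(1)$.

We now repeat the proof of Thm.~\ref{ThmRounding} with $o(1)$ in place of $\eps$ and with a different Step 2.
Let $\beta$ be as in Step 1.
Prop.~\ref{PropMain}(2) gives a small correction $\beta_n$ of $\beta$ with $\beta_n(A_{\leq n}) \subseteq F_n$.
It also gives a tame homomorphism $F_n \to A_{\leq n}$ close to $\beta^{-1}$.
The composition $F_n \to F_n$ is an automorphism by Prop.~\ref{PropMain}(1), so $\beta_n(A_{\leq n}) = F_n$.

Step 3 now yields isomorphisms $\gamma_n$ as in \eqref{EqSlab} that are $o(1)$-close to $\alpha$.
Their targets $F_{n-2}' \cap F_n$ are spin chains, whose sites are the algebras $N_p$ of the strip at $n$ and the commutants of the $N_p$ in the $Z_p$ of the strip at $n-2$.
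After regrouping at a fixed scale, each $\gamma_n$ is an $o(1)$-QCA between spin chains.
Thm.~\ref{ThmRounding} for $D = 1$ replaces it by a strict one at distance $o(1)$.
The tensor product of these over all even $n$ is a strict QCA on $\Z^2$ at distance $o(1)$ from $\alpha$, and its range is bounded by an absolute constant.
\end{proof}

\end{document}
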